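\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Cob}{\mathcal{C}ob}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\hfill\rule{2.5mm}{2.5mm}\smallskip}
\newcommand{\head}[1]{\medskip\begin{center}{\large\sc #1}\end{center}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\section*{Quantum Representations and the Congruence Subgroup Problem for Mapping Class Groups}
\end{center}

{\small\noindent{\bf Abstract:}
We prove that the projective mapping class group representations of 3-dimensional TQFT's have the congruence subgroup property in every genus. Given any TQFT over a finite ring, semisimple or not, and a surface $\Sigma$ with one boundary component, there is a finite group $G$ such that the mapping classes acting trivially on $\Hom(\pi_1\Sigma,G)$ act by scalars. The corresponding statement holds for closed surfaces of genus at least two. The cause is a property of the mapping class groups themselves: the congruence kernel in genus $g$ becomes central in the profinite completion in genus $g+1$. We draw two consequences in a fixed genus. Every finite quotient is central on the reducible elements of some congruence subgroup, and in large genus the Johnson filtration is eventually central modulo any given term of the lower central series of the Torelli group.}

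\begin{center}
{\large\sc Contents}\smallskip

\parbox[t]{10cm}{
1. Introduction

2. Mapping class groups and the category $\Cob$

3. Pushing a handle

4. Centrality after one stabilization

5. From TQFT's to finite groups

6. Back to a fixed genus}
\end{center}

\head{1. Introduction}

Hopf algebras produce representations of mapping class groups, and so do finite groups. Do the former reveal finite quotients which the latter miss?

The setting for this question is the category $\Cob$ of cobordisms between surfaces $\Sigma_g$ of genus $g$ with one boundary component. Kerler \cite{Ker} proved that it is generated by a Hopf algebra object, and asked for relations that would present $\Cob$ and the mapping class groups $\Gamma_g$ of the surfaces $\Sigma_g$. Such relations were found by Bobtcheva and Piergallini \cite{BP}, see also \cite{BBDP}. Every realization of this Hopf algebra, for example in a modular category \cite{KL}, gives projective representations of all $\Gamma_g$ at once. Reducing the coefficients gives finite quotients.

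The most elementary realization comes from a finite group $G$. In it $\Gamma_g$ permutes the set $\Hom(\pi_1\Sigma_g,G)$. We write $\Gamma_g(G)$ for the kernel of this action, and call a subgroup containing some $\Gamma_g(G)$ a {\em congruence subgroup}. Ivanov's congruence subgroup problem \cite{Iva06} asks whether all subgroups of finite index are of this kind. The answer is positive in genus at most two \cite{DDH,Asa,Bog09}. In higher genus there are reductions of the problem \cite{Bog14,Ken}, and a positive answer under the assumption that hyperbolic groups are residually finite \cite{Wil}.

Quantum representations are a natural place to look for counterexamples. Masbaum and Reid \cite{MR} and Funar \cite{Fun} used them to map each mapping class group of genus at least two onto groups $PSL_N(\F_q)$ with $N$ arbitrarily large, and their construction makes no reference to finite covers of the surface. For the closed torus, Ng and Schauenburg \cite{NS} proved that semisimple modular categories give only congruence quotients of $SL_2(\Z)$. We prove the higher genus counterpart for all TQFT's. The term is used in the wide sense of Definition~\ref{def-tqft}, which requires neither semisimplicity nor an underlying modular category.

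\begin{theorem}\label{thm-main}
Let $g\geq1$.
\begin{enumerate}
\item For every TQFT over a finite ring there is a finite group $G$ such that $\Gamma_g(G)$ lies in the kernel of the projective representation of $\Gamma_g$.
\item A subgroup of $\Gamma_g$ is a congruence subgroup if and only if it contains the kernel of the projective representation given by some TQFT over a finite ring.
\item If $g\geq2$ and the representation in part 1 factors through the mapping class group of the closed surface, then its kernel in that group is a congruence subgroup as well.
\end{enumerate}
\end{theorem}

Theories over fields are treated in Section~5.3. In particular, for each genus and level, all but finitely many of the quotients in \cite{MR,Fun} are congruence quotients.

The proof uses little about a TQFT beyond the fact that its representations continue to higher genus. It rests on the first part of the next theorem, which concerns arbitrary finite quotients. We write $\mathcal I_g$ for the Torelli group, $L_j$ for the terms of the lower central series, and $J_k(\Sigma_g)$ for the group of mapping classes acting trivially on $\pi_1\Sigma_g/L_{k+1}\pi_1\Sigma_g$.

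\begin{theorem}\label{thm-more}
\begin{enumerate}
\item Let $n>g\geq1$ and let $\rho:\Gamma_n\to Q$ be a finite quotient. Then some congruence subgroup of $\Gamma_g\subset\Gamma_n$ is mapped into the center of $Q$. Hence the congruence kernel of $\Gamma_g$ has central image in the profinite completion $\wh\Gamma_n$.
\item Let $g\geq2$ and let $\rho:\Gamma_g\to Q$ be a finite quotient. Then there is a congruence subgroup of $\Gamma_g$ all of whose reducible elements are mapped into the center of $Q$.
\item For every $j\geq1$ there are $k$ and $g_0$ such that
$[J_k(\Sigma_g),\Gamma_g]\subset L_j\mathcal I_g$ for all $g\geq g_0$.
\end{enumerate}
\end{theorem}

Part 3 is an integral counterpart of the theorem of Kupers and Randal-Williams \cite{KRW} that the kernel of the rational Johnson homomorphism is stably central. Their proof uses high-dimensional manifolds. One cannot replace ``central'' by ``trivial'' in part 3, since Hain \cite{Hai} showed that the two filtrations define different topologies on $\mathcal I_g$.

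The idea behind both theorems is to add a handle to $\Sigma_g$ and push one of its feet along loops in $\Sigma_g$. This gives a homomorphism $\pi_1\Sigma_g\to\Gamma_{g+1}$, so a finite quotient of $\Gamma_{g+1}$ determines a finite quotient of $\pi_1\Sigma_g$. A mapping class which acts trivially on the latter commutes, in $Q$, with the pushes. It also commutes with the twists on the new handle. A braid relation then expresses every Dehn twist of $\Sigma_g$ through these two kinds of elements.

Proving centrality of a congruence kernel after stabilization is a strategy familiar from Bass, Milnor and Serre \cite{BMS}. Point pushing underlies Asada's work \cite{Asa}. It was applied to quantum representations by Koberda and Santharoubane \cite{KS} and by Funar and Lochak \cite{FL}. When the pushes of a colored point act irreducibly, Schur's lemma already gives the congruence property for that particular representation. Similarly, combinatorial quantization \cite{AS,Fai} recovers the representations of a Hopf algebra from the action on holonomy matrices. Our argument needs neither irreducibility nor a linear structure.

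We do not solve the congruence subgroup problem itself. Two questions remain: whether $\wh\Gamma_g\to\wh\Gamma_{g+1}$ is injective, and whether the central elements in Theorem~\ref{thm-more}.1 are trivial. Positive answers to both would settle it.

\head{2. Mapping class groups and the category $\Cob$}

\paragraph{2.1 Surfaces and generators:}
For a compact oriented surface $S$, let $\Gamma(S)$ be the group of isotopy classes of homeomorphisms fixing the boundary pointwise. Let $T_c$ be the Dehn twist along a curve $c$. Our reference for standard facts is \cite{FM}.

We regard $\Sigma_n$ as the boundary connected sum of $n$ one-holed tori, choose a base point on the boundary, and put $\pi_n=\pi_1\Sigma_n$ and $\Gamma_n=\Gamma(\Sigma_n)$. For $g<n$ the first $g$ summands give an inclusion $\Gamma_g\subset\Gamma_n$. On $\pi_n=\pi_g*\pi_{n-g}$ this subgroup acts through the first factor. Any embedding of $\Sigma_g$ into $\Sigma_n$ which preserves orientation gives a conjugate inclusion.

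Let $a_j$ and $b_j$ be the meridian and the longitude of the $j$-th summand. Let $c_j$ be the standard band sum of $a_j$ and $a_{j+1}$. Its band crosses the gluing interval between the two summands once and misses $b_j$ and $b_{j+1}$. The twists $A_j$, $B_j$, $C_j$ along these curves generate $\Gamma_n$, see \cite[Section~2.3]{Ker}. They are all conjugate, since the curves are non-separating.

\paragraph{2.2 Congruence subgroups:}
For a finite group $G$ we have set
$$
\Gamma_g(G)=\{\phi\in\Gamma_g:\ \theta\circ\phi=\theta\ \mbox{ for all }\ \theta:\pi_g\to G\}.
$$
This is the kernel of the action on $\pi_g/K$, where $K$ is the intersection of the kernels of all $\theta$. Such subgroups $K$ are cofinal among the characteristic subgroups of finite index, so our notion of congruence subgroup is the usual one. Note that $\Gamma_g(G\times G')=\Gamma_g(G)\cap\Gamma_g(G')$ and that $\Gamma_n(G)\cap\Gamma_g=\Gamma_g(G)$.

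A hat denotes profinite completion. For a connected surface $S$ with a base point on its boundary we put
$$
\mathcal K(S)=\ker\bigl(\wh\Gamma(S)\longrightarrow\Aut(\wh{\pi_1S})\bigr).
$$
The {\em congruence kernel} is $\mathcal K_g=\mathcal K(\Sigma_g)$. It is the intersection of the closures of the groups $\Gamma_g(G)$ in $\wh\Gamma_g$.

\paragraph{2.3 Cobordisms:}
The category $\Cob$ has the surfaces $\Sigma_g$ as objects and connected, 2-framed relative cobordisms as morphisms. We need three facts from \cite[Section~2]{Ker} and \cite{KL}.
\begin{enumerate}
\item $\Cob$ is a braided tensor category with $\Sigma_g\otimes\Sigma_h=\Sigma_{g+h}$ and unit $\Sigma_0$.
\item Mapping cylinders identify $\Aut(\Sigma_g)$ with a central extension $\Gamma_g^*$ of $\Gamma_g$ by the group $\Z$ of framing changes. The map $\phi\mapsto\phi\otimes\id$ covers the inclusion $\Gamma_g\subset\Gamma_{g+h}$.
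\item There are handlebodies $H^+:\Sigma_0\to\Sigma_g$ and $H^-:\Sigma_g\to\Sigma_0$ with $H^-\circ H^+=\id$.
\end{enumerate}
An endomorphism $M$ of $\Sigma_0$ amounts to a closed 2-framed 3-manifold, and tensoring with it is a connected sum.

\begin{definition}\label{def-tqft}
A {\em TQFT} over a commutative ring $R$ is a functor $V$ from $\Cob$ to finitely generated $R$-modules such that $V(\id_{\Sigma_g}\otimes M)$ is a scalar for all $g$ and all $M:\Sigma_0\to\Sigma_0$.
\end{definition}

A change of framing is a morphism of this form, so a TQFT gives a projective representation of each $\Gamma_g$. The definition includes the non-semisimple theories of \cite{KL}, followed by any linear functor to finite dimensional vector spaces. It also includes the Reshetikhin--Turaev theories, after one caps each surface with a disc and each cobordism with $D^2\times[0,1]$.

\head{3. Pushing a handle}

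\paragraph{3.1 Adding a hole:}
Let $S$ be a connected surface with a base point on its boundary. Let $S^+$ be the boundary connected sum of $S$ with an annulus $E$, formed along an interval that ends at the base point. Denote by $d$ the boundary circle of $E$ which misses this interval. Then $\pi_1S^+=\pi_1S*\langle d\rangle$, and $\Gamma(S)\subset\Gamma(S^+)$ acts through the first factor.

Filling $d$ with a disc defines a retraction $\Gamma(S^+)\to\Gamma(S)$. By the capping sequence and the Birman exact sequence \cite[Chapters~3 and~4]{FM}, its kernel is a central extension of $\pi_1S$ by $\langle T_d\rangle$. The elements of the kernel push the hole along loops in $S$. Since $\pi_1S$ is free, we can choose a splitting homomorphism
$$
P:\ \pi_1S\longrightarrow\Gamma(S^+).
$$
The standard properties of point pushing take the following form.
\begin{enumerate}
\item[(P1)] The kernel of the retraction is $P(\pi_1S)\langle T_d\rangle$. Hence $\Gamma(S^+)=\langle T_d\rangle\,P(\pi_1S)\,\Gamma(S)$.
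\item[(P2)] For $\phi\in\Gamma(S)$ and $\gamma\in\pi_1S$ there is an integer $e$ with
$\phi\,P(\gamma)\,\phi^{-1}=P(\phi(\gamma))\,T_d^{\,e}$.
\item[(P3)] $P(\gamma)$ acts trivially on $\pi_1S^+/\langle\!\langle d\rangle\!\rangle=\pi_1S$. It sends $d$ to $\tilde\gamma^{-1}d\,\tilde\gamma$, where $\tilde\gamma\in\pi_1S^+$ is an element that maps to $\gamma$.
\end{enumerate}

\paragraph{3.2 Adding a handle:}
Now let $n>g\geq1$. We abbreviate $a=a_{g+1}$, $b=b_{g+1}$, $A=T_a$ and $B=T_b$. In the $(g+1)$-st summand of $\Sigma_n$, let $E$ be a regular neighborhood of the union of $a$, the gluing interval with $\Sigma_g$, and the part of the band of $c_g$ that joins them. This is an annulus, so we obtain an embedding $\Sigma_g^+\subset\Sigma_n$. The circle $d$ is isotopic to $a$, and $b$ crosses $E$ in one arc. We keep the letter $P$ for the resulting homomorphism
$$
P:\ \pi_g\longrightarrow\Gamma_n.
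$$

\begin{lemma}\label{lm-gen}
The subgroup $\Gamma_{g+1}\subset\Gamma_n$ is generated by $P(\pi_g)$, $A$ and $B$.
\end{lemma}

{\em Proof:} Let $U\subset\Gamma_{g+1}$ be the subgroup these elements generate, and let $c$ be a simple closed curve in $\Sigma_g$. Join $c$ to $d$ by an embedded arc in $\Sigma_g^+$ which misses $b$ and meets $c$ only at its end point. Let $c'$ be the band sum of $c$ and $d$ along this arc.

The curves $c$ and $c'$ become isotopic when $d$ is filled. By (P1) the element
$$
X=T_{c'}\,T_c^{-1}
$$
therefore lies in $P(\pi_g)\langle A\rangle\subset U$. Since $c$ is disjoint from both $c'$ and $b$, we have
$$
BXB=T_c^{-1}\,(B\,T_{c'}B)\qquad\mbox{and}\qquad XBX=T_c^{-2}\,(T_{c'}B\,T_{c'}).
$$
The curves $c'$ and $b$ meet once, so the two expressions in parentheses are equal. Consequently
\begin{equation}\label{eq-twist}
T_c\;=\;(BXB)\,(XBX)^{-1}.
\end{equation}
Thus $U$ contains $T_c$, and also $T_{c'}=XT_c$. It follows that $U$ contains the generators of $\Gamma_g$. Choosing $c=a_g$ and $c'=c_g$, we see that it contains $C_g$. The two remaining generators of $\Gamma_{g+1}$ are $A$ and $B$.
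\ep

For $c=a_g$, equation (\ref{eq-twist}) is the braid relation between $B_{g+1}$ and $C_g$. This is the type of relation that was left open in \cite[Section~6.2]{Ker}.

\head{4. Centrality after one stabilization}

\paragraph{4.1 The criterion:}
We keep the notation of Section~3.2. In the next statement the group $Q$ need not be finite, and $m=0$ is allowed.

\begin{propos}\label{pp-central}
Let $\rho:\Gamma_n\to Q$ be a surjective homomorphism, and let $m\geq0$ be an integer with $\rho(A)^m=1$. Let $\sigma$ be the action of $\Gamma_n$ on $H_1(\Sigma_n;\Z/m)$, and put
$$
\theta=(\rho\circ P,\ \sigma\circ P):\ \pi_g\longrightarrow Q\times\Aut\,H_1(\Sigma_n;\Z/m).
$$
If $\phi\in\Gamma_g$ satisfies $\sigma(\phi)=1$ and $\theta\circ\phi=\theta$, then $\rho(\phi)$ is central in $Q$.
\end{propos}

{\em Proof:} Let $\gamma\in\pi_g$. By (P2) there is an integer $e$ with
\begin{equation}\label{eq-conj}
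\phi\,P(\gamma)\,\phi^{-1}=P(\phi(\gamma))\,A^e.
\end{equation}
Apply $\sigma$ to this equation. Since $\sigma(\phi)=1$ and $\sigma P(\phi(\gamma))=\sigma P(\gamma)$, we get $\sigma(A)^e=1$. Now $A^e$ sends $[b]$ to $[b]\pm e[a]$, so $e\in m\Z$ and $\rho(A)^e=1$.

Next apply $\rho$ to (\ref{eq-conj}). Since $\rho P(\phi(\gamma))=\rho P(\gamma)$, we find that $\rho(\phi)$ commutes with $\rho P(\gamma)$. Moreover, $\phi$ commutes with $A$ and $B$, because $a$ and $b$ are disjoint from $\Sigma_g$. By Lemma~\ref{lm-gen} the element $\rho(\phi)$ commutes with $\rho(\Gamma_{g+1})$. The generators of $\Gamma_n$ that are not generators of $\Gamma_{g+1}$ are twists along curves disjoint from $\Sigma_g$, and they commute with $\phi$ too.
\ep

\paragraph{4.2 Finite quotients:}
Suppose that $Q$ is finite. Take $m$ to be the order of $\rho(A)$, and put
$$
G=\theta(\pi_g)\times\Z/m.
$$
Every $\phi\in\Gamma_g(G)$ fixes $\theta$ and acts trivially on homology modulo $m$. By Proposition~\ref{pp-central} the group $\rho(\Gamma_g(G))$ is central. As $\mathcal K_g$ lies in the closure of $\Gamma_g(G)$, its image is central in every finite quotient of $\Gamma_n$. This proves the first part of Theorem~\ref{thm-more}.

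\begin{cor}\label{cor-char}
\begin{enumerate}
\item Let $N\subset\Gamma_g$ be a normal subgroup of finite index such that $\Gamma_g/N$ has trivial center. Then $N$ is a congruence subgroup if and only if $N\supset N'\cap\Gamma_g$ for some subgroup $N'$ of finite index in $\Gamma_{g+1}$.
\item If $\wh\Gamma_g\to\wh\Gamma_{g+1}$ is injective, then $\mathcal K_g$ is central in $\wh\Gamma_g$.
\end{enumerate}
\end{cor}

{\em Proof:} If $N\supset\Gamma_g(G)$, take $N'=\Gamma_{g+1}(G)$. Conversely, given $N'$, we may assume that it is normal. Then some $\Gamma_g(G)$ is central in $\Gamma_g/(N'\cap\Gamma_g)$, hence trivial in $\Gamma_g/N$. The second assertion is immediate.
\ep

\head{5. From TQFT's to finite groups}

\paragraph{5.1 Regluing and connected sum:}
A central element of a reducible representation need not be a scalar. To identify the central elements that occur, we use the braiding and the handlebodies of $\Cob$. For $\phi\in\Gamma_g^*$ let
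$$
M_\phi=H^-\circ\phi\circ H^+:\ \Sigma_0\longrightarrow\Sigma_0.
$$
This is the 3-sphere reglued by $\phi$ along its Heegaard surface of genus $g$.

\begin{propos}\label{pp-sum}
Let $V$ be a functor from $\Cob$ to any category, and suppose that the group $V(\Gamma_{2g}^*)$ is finite. Then there is a finite group $G$ such that
$$
V(\phi)\;=\;V(\id_{\Sigma_g}\otimes M_\phi)
$$
for every $\phi\in\Gamma_g^*$ whose image in $\Gamma_g$ lies in $\Gamma_g(G)$.
\end{propos}

{\em Proof:} Let $Z\subset V(\Gamma_{2g}^*)$ be the image of the framing changes. It is central, and $Q=V(\Gamma_{2g}^*)/Z$ is a finite quotient of $\Gamma_{2g}$. Choose $G$ as in Section~4.2 with $n=2g$, and let $\phi$ be as in the statement. Then $V(\phi\otimes\id)$ is central modulo $Z$. Hence
$$
\psi\;\longmapsto\;[\,V(\phi\otimes\id),\,V(\psi)\,]
$$
is a homomorphism to the abelian group $Z$, and it factors through $\Gamma_{2g}$. It is trivial on $B_{2g}$, which has a lift of the form $\id_{\Sigma_g}\otimes\psi'$. All generators are conjugate to $B_{2g}$, so the homomorphism is trivial. Thus $V(\phi\otimes\id)$ is central in $V(\Gamma_{2g}^*)$.

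The braiding of $\Sigma_g$ with itself is an element of $\Gamma_{2g}^*$. By naturality it conjugates $\phi\otimes\id$ into $\id\otimes\phi$. We conclude that
$$
V(\phi\otimes\id)=V(\id\otimes\phi).
$$
Compose both sides with $V(\id\otimes H^+)$ on the right and $V(\id\otimes H^-)$ on the left. The left side becomes $V(\phi)$, because $H^-\circ H^+=\id$. The right side becomes $V(\id\otimes M_\phi)$.
\ep

For a TQFT over a finite ring the finiteness hypothesis holds, and $V(\id\otimes M_\phi)$ is a scalar. This proves the first part of Theorem~\ref{thm-main}.

\paragraph{5.2 The converse:}
For a finite group $G$, let $V_G(\Sigma_g)$ be the $\F_2$-vector space with basis $\Hom(\pi_g,G)$. Given $M:\Sigma_g\to\Sigma_h$, join the two base points by the vertical arc in the cylindrical part of $\partial M$. Define the $(\theta',\theta)$ entry of $V_G(M)$ to be the number, modulo 2, of homomorphisms $\pi_1M\to G$ which restrict to $\theta$ on $\pi_g$ and to $\theta'$ on $\pi_h$. This is the familiar finite gauge theory.

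By van Kampen's theorem $V_G$ is a functor, and $V_G(\id\otimes M)$ is the scalar $|\Hom(\pi_1M,G)|$ for $M:\Sigma_0\to\Sigma_0$. A mapping class acts by a permutation matrix, which is scalar only if it is the identity. The projective kernel of $V_G$ is therefore $\Gamma_g(G)$. This gives the second part of Theorem~\ref{thm-main}.

\paragraph{5.3 Theories over a field:}
Let $V$ be a TQFT over a field, and choose bases of $V(\Sigma_g)$ and $V(\Sigma_{2g})$. The groups $\Gamma_g^*$ and $\Gamma_{2g}^*$ are finitely generated. Hence some finitely generated subring $R$ contains the entries of all their matrices, as well as those of $V(\id\otimes H^{\pm})$.

\begin{cor}\label{cor-field}
For every ideal $\mathfrak a\subset R$ of finite index, the kernel of the projective representation of $\Gamma_g$ over $R/\mathfrak a$ is a congruence subgroup. The kernel of the projective representation on $V(\Sigma_g)$ is an intersection of congruence subgroups.
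\end{cor}

{\em Proof:} The proof of Proposition~\ref{pp-sum} involves only products of the matrices just listed, so it applies to their reductions modulo $\mathfrak a$. For the second claim, recall that a finitely generated commutative ring is residually finite. A matrix over $R$ which is not scalar thus remains non-scalar modulo some $\mathfrak a$.
\ep

Over a number field we can take $R=\mathcal O[1/N]$, where $\mathcal O$ is the ring of integers and $N$ is a suitable integer. The corollary then applies to all non-zero ideals prime to $N$.

\paragraph{5.4 Closed surfaces:}
Let $g\geq2$. Write $\overline\Sigma_g$ for the closed surface, $\Mod_g$ for its mapping class group, and $\Mod_g^1$ for the group with one marked point. The latter is the quotient of $\Gamma_g$ by the boundary twist. A congruence subgroup of $\Mod_g$ is one that contains the kernel of the outer action on a finite characteristic quotient of $\pi_1\overline\Sigma_g$.

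Let $\check\Gamma_g$, $\check\Mod{}_g^1$ and $\check\Mod_g$ be the closures of the three groups in $\Aut(\wh\pi_g)$, $\Out(\wh\pi_g)$ and $\Out(\wh{\pi_1\overline\Sigma_g})$ respectively. We have surjections
$$
\check\Gamma_g\;\longrightarrow\;\check\Mod{}_g^1\;\longrightarrow\;\check\Mod_g.
$$
An element of the first kernel is an inner automorphism of $\wh\pi_g$ that fixes the boundary word. The centralizer of this word in the free profinite group is the closure of the cyclic group it generates. Hence the first kernel is topologically generated by the boundary twist. For the second we use a known result.

\begin{theorem}[\cite{Bog14}, see also \cite{HM}]
The kernel of $\check\Mod{}_g^1\to\check\Mod_g$ is the closure of the point pushing subgroup $\pi_1\overline\Sigma_g$.
\end{theorem}

Now consider a finite quotient of $\Mod_g$ whose kernel in $\Gamma_g$ is a congruence subgroup. It extends continuously to $\check\Gamma_g$. It is trivial on the boundary twist and on the point pushes, so it descends to $\check\Mod_g$. This proves the third part of Theorem~\ref{thm-main}.

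The quotients $\Mod_g\to PSL_N(\F_q)$ of \cite{MR,Fun} are reductions of Reshetikhin--Turaev representations defined over cyclotomic fields. By Corollary~\ref{cor-field} and the preceding paragraph, their kernels are congruence subgroups, with at most finitely many exceptions for each genus and level.

\head{6. Back to a fixed genus}

\paragraph{6.1 Reducible mapping classes:}
A mapping class is {\em reducible} if it preserves, up to isotopy, a non-empty system of disjoint essential curves that are not parallel to the boundary. To handle the pieces obtained by cutting, we need to know that holes do not enlarge the congruence kernel, apart from their own twists. This goes back to \cite{Asa}, and we include the short argument.

\begin{lemma}\label{lm-hole}
Every element of $\mathcal K(S^+)$ has the form $T_d^{\,e}z_0$, where $e\in\wh\Z$ and $z_0$ is the image of an element of $\mathcal K(S)$.
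\end{lemma}

{\em Proof:} By (P1) and compactness we can write the element as $T_d^{\,e}P(w)z_0$, with $e\in\wh\Z$, $w\in\wh{\pi_1S}$ and $z_0\in\wh\Gamma(S)$. The first two factors act trivially on the quotient $\wh{\pi_1S}$ of $\wh{\pi_1S^+}$, so $z_0\in\mathcal K(S)$. Then $z_0$ acts trivially on $\wh{\pi_1S^+}$. The twist $T_d$ does so as well, and hence so does $P(w)$.

Let $f:\pi_1S\to G$ be a homomorphism to a finite group. Extend it to a homomorphism $\pi_1S^+\to\F_2[G]\rtimes G$ by sending $d$ to the basis vector $[1]$. By (P3) the image of $P(\gamma)(d)$ is the basis vector $[f(\gamma)^{-1}]$. By continuity this also holds with $w$ in place of $\gamma$. Since $P(w)$ fixes $d$, we get $f(w)=1$. As $f$ was arbitrary, $w=1$.
\ep

Let $g\geq2$, and let $c\subset\Sigma_g$ be an oriented essential curve not parallel to the boundary. Write $\overline{St}(c)$ for the closure of its stabilizer in $\wh\Gamma_g$.

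\begin{lemma}\label{lm-stab}
The group $\mathcal K_g\cap\overline{St}(c)$ is central in $\wh\Gamma_g$.
\end{lemma}

{\em Proof:} Let $z$ be an element of this group. Cut along $c$, and let $S$ be the piece containing $\partial\Sigma_g$. The fundamental group of each piece is a finitely generated subgroup of $\pi_g$. By M.~Hall's theorem its profinite completion embeds in $\wh\pi_g$. We also recall from Sections~2.2 and~4.2 that, for any embedding $\Sigma_h\subset\Sigma_g$ with $h<g$, the image of $\mathcal K_h$ is central and lies in $\mathcal K_g$.

Suppose first that $c$ is non-separating. Then $S\cong(\Sigma_{g-1}^+)^+$, and $z$ is the image of an element of $\wh\Gamma(S)$. This element lies in $\mathcal K(S)$, since $\wh{\pi_1S}$ embeds in $\wh\pi_g$. Two applications of Lemma~\ref{lm-hole} give $z=T_c^{\,e}z_0$, with $z_0$ in the image of $\mathcal K_{g-1}$. Hence $T_c^{\,e}\in\mathcal K_g$. The action on homology shows that $e=0$, so $z=z_0$ is central.

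Now suppose that $c$ separates. The other piece is a copy of $\Sigma_h$ with $0<h<g$, and $S\cong\Sigma_{g-h}^+$. We can write $z=z'z''$, with $z'$ coming from $\wh\Gamma(S)$ and $z''$ from $\wh\Gamma_h$. Both $z$ and $z''$ act trivially on $\wh{\pi_1S}$, so $z'$ comes from $\mathcal K(S)$. By Lemma~\ref{lm-hole} we have $z'=z_0T_c^{\,e}$, with $z_0$ in the image of $\mathcal K_{g-h}$. Then $T_c^{\,e}z''=z_0^{-1}z$ comes from $\wh\Gamma_h$ and acts trivially on $\wh\pi_g$. It therefore comes from $\mathcal K_h$. Thus $z$ is a product of two central elements.
\ep

We can now prove the second part of Theorem~\ref{thm-more}. Extend $\rho$ to $\wh\Gamma_g$, and for each finite group $G$ consider the compact set
$$
\{z\in\overline{St}(c)\cap\overline{\Gamma_g(G)}:\ \rho(z)\mbox{ is not central}\}.
$$
These sets are closed under finite intersections, and by Lemma~\ref{lm-stab} their total intersection is empty. Hence one of them is empty. There are finitely many $\Gamma_g$-orbits of oriented curves, and the groups $\Gamma_g(G)$ are normal. So a single $G$ works for all $c$, and we may enlarge it by a factor $\Z/3$.

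By a theorem of Ivanov \cite[Chapter~1]{Iva92}, a mapping class that acts trivially on homology modulo 3 and preserves a system of curves fixes each of them together with its orientation. Every reducible element of $\Gamma_g(G)$ thus lies in the stabilizer of some $c$, and its image is central.

\paragraph{6.2 The Johnson filtration:}
It remains to prove the third part of Theorem~\ref{thm-more}. Put $H=H_1(\Sigma_g;\Z)$. We use two known results.
\begin{enumerate}
\item[(J)] For $g\geq3$ the $\Gamma_g$-module $H_1(\mathcal I_g;\Z)$ has a filtration with quotients $\Z/2$, $H/2$, $\Lambda^2(H/2)$ and $\Lambda^3H$ (Johnson \cite{Joh}).
\item[(CP)] For every $k$ there is a number $g_k$ such that, for all $g$, the group $J_k(\Sigma_g)$ is generated by elements supported on subsurfaces with one boundary component and genus at most $g_k$ (Church and Putman \cite{CP}).
\end{enumerate}

Fix $j$, let $g\geq3$, and let $\rho:\Gamma_g\to Q=\Gamma_g/L_j\mathcal I_g$ be the projection. Let $P:\pi_{g-1}\to\Gamma_g$ be the homomorphism of Section~3.2, so that $a=a_g$.

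\begin{lemma}\label{lm-nil}
The group $\rho P(\pi_{g-1})$ is nilpotent of class at most $k$, where $k\geq1$ depends only on $j$.
\end{lemma}

{\em Proof:} By (P3) the pushes preserve the flag $\Z[a]\subset[a]^\perp\subset H$ and act trivially on $\Z[a]$ and on $[a]^\perp/\Z[a]$. They preserve the intersection form, so they also act trivially on $H/[a]^\perp$. Hence their image in $\Gamma_g/\mathcal I_g$ is nilpotent of class at most two.

Each tensor power $H^{\otimes r}$ inherits a filtration of length $2r+1$ on whose quotients the pushes act trivially. By (J), the module $H_1(\mathcal I_g;\Z)$ has such a filtration too, of length bounded independently of $g$. The same then holds for $L_i\mathcal I_g/L_{i+1}\mathcal I_g$, which is a quotient of its $i$-th tensor power. Intersecting these filtrations for $i<j$ with $\rho P(\pi_{g-1})$, and adding the two steps above, gives a central series whose length is bounded in terms of $j$.
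\ep

Apply Proposition~\ref{pp-central} to $\Gamma_{g-1}\subset\Gamma_g$ with $m=0$. Here $\sigma$ factors through $\rho$, so by Lemma~\ref{lm-nil} the homomorphism $\theta$ factors through $\pi_{g-1}/L_{k+1}\pi_{g-1}$. Every $\phi\in J_k(\Sigma_{g-1})$ thus satisfies $\sigma(\phi)=1$ and $\theta\circ\phi=\theta$, and has central image in $Q$.

Finally, let $g>g_k$. Each generator in (CP) is then conjugate to an element of $J_k(\Sigma_g)\cap\Gamma_{g-1}$. This group is $J_k(\Sigma_{g-1})$, because $\pi_{g-1}$ is a free factor of $\pi_g$. Hence all of $J_k(\Sigma_g)$ has central image in $Q$. This is the third part of Theorem~\ref{thm-more}, with $g_0=\max(3,g_k+1)$.

\end{document}
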